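\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bN}{\mathbb N}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\re}{\operatorname{Re}}

\title{The growth of the constant in von Neumann's inequality on the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that von Neumann's inequality for $d$ commuting contractions and polynomials of degree $n$ fails by a factor of at least $(\log n)^{d-3-o(1)}$. Thus the exponent in Hartz's upper bound $(\log n)^{d-2}$ cannot be lowered by more than one. For three contractions, we obtain the lower bound $(\log n)^{2/3-o(1)}$.
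\end{abstract}

\maketitle

\section{Introduction}

By theorems of von Neumann \cite{vN} and And\^o \cite{Ando}, the inequality
\[
\|p(T_1,\ldots,T_d)\|\le\|p\|_\infty=\sup\{|p(z)|:z\in\overline{\bD}^d\}
\]
holds for all polynomials $p$ and all commuting Hilbert space contractions $T_1,\ldots,T_d$ if $d\le2$. For $d\ge3$, it holds for special classes, such as the multivariable weighted shifts \cite{H17}. In general it is false, as was shown by Kaijser--Varopoulos \cite{Var} and Crabb--Davie \cite{CD}.

To measure the failure, let $C_d(n)$ be the least constant such that
\[
\|p(T_1,\ldots,T_d)\|\le C_d(n)\|p\|_\infty
\]
for all $d$-tuples of commuting contractions and all $p\in\bC[z_1,\ldots,z_d]$ of degree at most $n$. Dixon \cite{Dixon} studied the case of fixed degree and large $d$. For fixed $d\ge3$, it was a long-standing question whether $C_d(n)$ is bounded; see \cite[Chapter 5]{Paulsen} and \cite[Chapter 1]{Pisier}. Building on work of Bourgain and Daher, Hartz \cite[Section 3]{H25} proved that
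\begin{equation}\label{eq:upper}
C_d(n)\lesssim(\log(n+1))^{d-2}.
\end{equation}
Throughout, implied constants depend only on $d$. The recent preprint \cite{Triples} shows that $C_3(n)$ is unbounded. (We have seen only its statement, not its proof, and we do not use it.)

The purpose of this article is to show that \eqref{eq:upper} is close to the truth for every $d$.

\begin{thm}\label{thm:main}
Let $d\ge3$ and $n\ge16$. There exist commuting contractive $n\times n$ matrices $T=(T_1,\ldots,T_d)$ and a polynomial $p$ of degree at most $n$ with $\|p\|_\infty=1$ such that the following holds.
\begin{enumerate}
\item[(a)] If $d\ge4$, then
\[
\|p(T)\|\gtrsim\frac{(\log n)^{d-3}}{(\log\log n)^{A}},\qquad A=d\,2^{d+1}.
\]
\item[(b)] If $d=3$, then
\[
\|p(T)\|\gtrsim\Big(\frac{\log n}{\log\log n}\Big)^{2/3}.
\]
\end{enumerate}
\end{thm}

Together with \eqref{eq:upper}, this places the growth exponent of $C_d(n)$ in the interval $[d-3,d-2]$, and in $[2/3,1]$ if $d=3$. We do not determine its exact value.

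The theorem also bears on two other known estimates. For $n\times n$ matrices and polynomials of arbitrary degree, von Neumann's inequality holds up to a factor of order $(\log(n+1))^d$ \cite[Corollary 4.21]{Pisier}. By Theorem \ref{thm:main}, this exponent cannot be lowered by more than three. Next, let $C(d,n)$ be the best constant for homogeneous polynomials of degree $n$. Then $C(d,n)\lesssim(\log(n+1))^{d-3}$ by \cite[Theorem 1.1]{H25}. Homogenizing $p$ and adjoining the identity to $T$ shows that $C(d,n)\ge C_{d-1}(n)$, so we obtain the following.

\begin{cor}
If $d\ge5$, then $C(d,n)\ge(\log n)^{d-4-o(1)}$. Moreover, $C(4,n)\ge(\log n)^{2/3-o(1)}$. \qed
\end{cor}

Theorem \ref{thm:main} should also be compared with the result of \cite{H17}, where the constant is $1$ for weighted shifts with positive scalar weights. That result does not extend to operator weights \cite{GKT}. The tuple $(T_r\otimes M_{z_r})_r$ on $\bC^n\otimes H^2(\bD^d)$ is a weighted shift with constant matrix weights, and $\|p(T\otimes M_z)\|\ge\|p(T)\|$. Hence the lower bounds above already occur for weighted shifts with $n\times n$ weights.

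The idea of the proof is to add about $m^{d-1}$ rescaled copies of one linear functional, where $m$ is roughly $\log n$. In order to come from commuting contractions, each copy needs a diagonal correction, but the corrections can be shared. If they vanish at all multi-indices with three zero coordinates, then their total cost is only about $m^2$. The main work is to find such a functional which is also concentrated on a set where a bounded analytic function peaks. A single bounded function then detects all copies at once.

The article is organized as follows. Section \ref{sec:method} describes the method of adding copies. Section \ref{sec:prelim} collects some facts about permutations and lacunary series. Parts (a) and (b) of Theorem \ref{thm:main} are proved in Sections \ref{sec:proof} and \ref{sec:three}.

\section{A general method for violating von Neumann's inequality}\label{sec:method}

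Let $\cP=\bC[z_1,\ldots,z_d]$ and $\bN=\{0,1,\ldots\}$. Integrals are taken over $\bT^d$ with respect to normalized Haar measure, and $\int\cdot\,dz_r$ denotes the mean in the $r$-th variable. We write $\langle f,g\rangle=\int f\overline g$ and $\|f\|_2^2=\langle f,f\rangle$. Let $\ve_1,\ldots,\ve_d$ be the unit multi-indices, let $\one=(1,\ldots,1)$, and put
\[
u=z_1\cdots z_d,\qquad z^{[N]}=(z_1^{N_1},\ldots,z_d^{N_d}).
\]
In the last notation, an integer $N$ stands for $N\one$. A \emph{path} is a finite sequence in $\bZ^d$ in which every step adds some $\ve_r$.

A \emph{form} is the quadratic form $Q$ of a Hermitian sesquilinear form on $\cP$. It need not be positive. For a real function $\omega$ on $\bN^d$, we have the diagonal form
\[
[\omega](\xi)=\sum_\alpha\omega(\alpha)|\wh\xi(\alpha)|^2.
\]
Put $\Delta_rQ(\xi)=Q(\xi)-Q(z_r\xi)$. We call $Q$ \emph{decreasing} if $\Delta_rQ\ge0$ for all $r$. Positive decreasing forms describe cyclic tuples of commuting contractions. This point of view goes back to Agler and is developed by Hartz and Wang \cite{HW}. For a bilinear map $\kappa:\cP\times\cP\to\bC$, put
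\[
\partial_r\kappa(\xi,\eta)=\kappa(z_r\xi,\eta)-\kappa(\xi,z_r\eta).
\]

\begin{defn}
A decreasing form $Q$ \emph{controls} $g\in\cP$ if there is a bilinear map $\kappa$ such that for all $f,\xi,\eta\in\cP$ and all $r$,
\begin{align}
\kappa(f,1)-\kappa(1,f)&=\langle f,g\rangle,\label{eq:c1}\\
2|\partial_r\kappa(\xi,\eta)|&\le\Delta_rQ(\xi)+\Delta_rQ(\eta).\label{eq:c2}
\end{align}
\end{defn}

If $Q_i$ controls $g_i$, then $\sum Q_i$ controls $\sum g_i$. We may add a decreasing form to $Q$, multiply $g$ by a unimodular constant, or rotate $Q$ and $g$ simultaneously by an element of $\bT^d$.

\begin{prop}\label{prop:model}
Suppose that $Q\ge0$ controls a polynomial $g$ of degree at most $n$. Then there is a tuple $T$ of commuting contractive matrices of size at most $(n+1)^d$ such that $|\langle f,g\rangle|\le Q(1)\|f(T)\|$ for all $f\in\cP$.
\end{prop}

\begin{proof}
Let $\ell_\xi(\eta)=\kappa(\xi,\eta)-\kappa(1,\xi\eta)$ and
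\[
G(\xi)=Q(\xi)+\sup_{\eta\in\cP}\big(2\re\ell_\xi(\eta)-Q(\eta)\big).
\]
The supremum is the squared norm of $\ell_\xi$ with respect to the Hilbertian seminorm $Q^{1/2}$. Since $\ell_{z_r\xi}(\eta)=\ell_\xi(z_r\eta)+\partial_r\kappa(\xi,\eta)$, inequality \eqref{eq:c2} gives
\[
Q(z_r\xi)+2\re\ell_{z_r\xi}(\eta)-Q(\eta)\le Q(\xi)+2\re\ell_\xi(z_r\eta)-Q(z_r\eta).
\]
Hence $G(z_r\xi)\le G(\xi)$. Moreover, $G(1)=Q(1)$ because $\ell_1=0$. Thus $G$ is finite on $\cP$ and is a positive decreasing form. By \eqref{eq:c1}, we have $|\langle f,g\rangle|^2=|\ell_f(1)|^2\le Q(1)G(f)$.

The coordinate multiplications define commuting contractions $S_r$ on the Hausdorff completion of $(\cP,G)$. If $x$ is the class of $1$, then $\langle f,g\rangle=\langle f(S)x,y\rangle$ for a vector $y$ with $\|x\|\|y\|\le Q(1)$. Since $x$ is cyclic, $S^{*\alpha}y=0$ for $|\alpha|>n$. Let $T$ be the compression of $S$ to the co-invariant subspace spanned by the vectors $S^{*\alpha}y$.
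\end{proof}

Next, we rescale forms. Given a $d$-tuple $N$ of positive integers, write each $\xi\in\cP$ as $\sum_{0\le\gamma\le N-\one}z^\gamma\xi_\gamma(z^{[N]})$, and define
\[
Q^N(\xi)=\sum_\gamma Q(\xi_\gamma),\qquad
\kappa^N(\xi,\eta)=\sum_\gamma\kappa(\xi_\gamma,\eta_{N-\one-\gamma}).
\]
Then $[\omega]^N=[\omega(\lfloor\cdot/N\rfloor)]$, where division and rounding are coordinatewise.

Fix $k\in\{2,3\}$. Let $Z\subset\bN^d$ be the set of multi-indices with at least $k$ zero coordinates, and let $\Pi$ be the orthogonal projection of $\cP$ onto the span of $\{z^\alpha:\alpha\notin Z\}$. We call $q\in\cP$ \emph{symmetric of order $a$} if $u^a\overline q$ is a unimodular multiple of $q$ on $\bT^d$. Such a polynomial has degree at most $a$ in each variable.

\begin{lem}\label{lem:scale}
Suppose that $Q$ controls $g$.
\begin{enumerate}
\item[(a)] The form $Q^N$ controls $z^{N-\one}g(z^{[N]})$.
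\item[(b)] Let $q$ be symmetric of order $a$ and let $N>2a$ be an integer. Then $\widetilde Q(\xi)=Q^N(q\xi)$ controls $|q|^2u^{N-1-a}g(z^{[N]})$, and $\widetilde Q(1)=\|q\|_2^2Q(1)$. If $\lambda\ge0$ and $Q(\xi)\ge-\lambda\|\Pi\xi\|_2^2$ for all $\xi$, then $\widetilde Q(\xi)\ge-\lambda\|q\Pi\xi\|_2^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We have $(z_r\xi)_\gamma=\xi_{\gamma-\ve_r}$ if $\gamma_r\ge1$, and $(z_r\xi)_\gamma=z_r\xi_{\gamma+(N_r-1)\ve_r}$ if $\gamma_r=0$. Therefore
\begin{equation}\label{eq:scale}
\begin{aligned}
\Delta_rQ^N(\xi)&=\sum_{\gamma_r=N_r-1}\Delta_rQ(\xi_\gamma),\\
\partial_r\kappa^N(\xi,\eta)&=\sum_{\gamma_r=N_r-1}\partial_r\kappa(\xi_\gamma,\eta_{\gamma'}),
\end{aligned}
\end{equation}
where $\gamma'_r=N_r-1$ and $\gamma'_s=N_s-1-\gamma_s$ for $s\ne r$. This gives \eqref{eq:c2}. Also, $\kappa^N(f,1)-\kappa^N(1,f)=\langle f_{N-\one},g\rangle$, which is \eqref{eq:c1}.

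(b) The map $(\xi,\eta)\mapsto\kappa^N(q\xi,q\eta)$ satisfies \eqref{eq:c2} for $\widetilde Q$. All $q_\gamma$ are constants. Hence $\widetilde Q(1)=\|q\|_2^2Q(1)$ and
\[
\kappa^N(qf,q)-\kappa^N(q,qf)=\langle(q^2f)_{(N-1)\one},g\rangle=\langle f,\overline q^{\,2}u^{N-1}g(z^{[N]})\rangle.
\]
Here $\overline q^{\,2}$ is a unimodular multiple of $u^{-a}|q|^2$. For the last assertion, note that $q\xi$ and $q\Pi\xi$ have the same coefficient at every $\alpha$ with $\lfloor\alpha/N\rfloor\notin Z$.
\end{proof}

We now add many rescaled copies of $g$. Let $2\le m\le D$ be integers, and put
\[
B=D^{2d+2},\qquad J=\{j\in\bN^d:|j|=m\},\qquad N_j=(B^{j_1},\ldots,B^{j_d}).
\]
Note that $|J|\asymp m^{d-1}$. Given points $\zeta_j\in\bT^d$ for $j\in J$, define
\[
V_jh(z)=h\big((\zeta_jz)^{[N_j]}\big),\qquad U_jh=z^{N_j-\one}V_jh.
\]

\begin{prop}\label{prop:sum}
Suppose that $Q$ controls $g$, where $\deg g\le D$ and $\|g\|_2\le D$. Suppose also that $Q\ge-[\omega]$, where $\omega(\alpha)=\lambda_i\ge0$ whenever $\alpha$ has exactly $i$ zero coordinates. Let $p$ belong to the unit ball of the polydisc algebra, and put
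\[
\Lambda=m^{d-1}|Q(1)|+\sum_{i=0}^d\lambda_im^i,\qquad
\Gamma=\Big|\Big\langle p,\sum_{j\in J}U_jg\Big\rangle\Big|.
\]
Then there are a polynomial $\widetilde p$ with $\|\widetilde p\|_\infty\le3$ and a tuple $T$ of commuting contractive matrices such that
\[
\Gamma-3\lesssim\Lambda\,\|\widetilde p(T)\|.
\]
The degree of $\widetilde p$ and the size of $T$ are at most $n_0$, where $\log n_0\lesssim m\log D$.
\end{prop}

\begin{proof}
Let $\sigma=1-D^{-2d}$ and write $\xi^\sigma(z)=\xi(\sigma z)$. Put $Q_\sigma(\xi)=Q(\xi^\sigma)$ and $\kappa_\sigma(\xi,\eta)=\kappa(\xi^\sigma,\eta^\sigma)$. Then $\kappa_\sigma$ satisfies \eqref{eq:c1} for $g^\sigma$. Moreover, $\partial_r\kappa_\sigma(\xi,\eta)=\sigma\,\partial_r\kappa(\xi^\sigma,\eta^\sigma)$ and
\[
\Delta_rQ_\sigma(\xi)=\Delta_rQ(\xi^\sigma)+(1-\sigma^2)Q(z_r\xi^\sigma)\ge\Delta_rQ(\xi^\sigma)-[c_r](\xi),
\]
where
\[
c_r(\alpha)=(1-\sigma^2)\sigma^{2|\alpha|}\omega(\alpha+\ve_r).
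\]
So $\kappa_\sigma$ satisfies \eqref{eq:c2} with $\Delta_rQ_\sigma+[c_r]$ on the right. By \eqref{eq:scale}, the same holds for $\kappa_\sigma^{N_j}$ and $\Delta_rQ_\sigma^{N_j}+[c_{j,r}]$. Here $c_{j,r}(\alpha)=c_r(\lfloor\alpha/N_j\rfloor)$ if the step $\alpha\to\alpha+\ve_r$ changes $\lfloor\alpha/N_j\rfloor$, and $c_{j,r}(\alpha)=0$ otherwise.

Give this step the cost $\sum_jc_{j,r}(\alpha)$. For $\alpha\in\bN^d$, let $W(\alpha)$ be the supremum of the total costs of paths starting at $\alpha$. We claim that
\begin{equation}\label{eq:cost}
W(0)\lesssim\sum_{i=0}^d\lambda_im^i.
\end{equation}
Fix a path starting at $0$. Call $j$ \emph{$i$-active} if the path contains a point $\beta$ such that $\lfloor\beta/N_j\rfloor$ has all coordinates less than $B$ and exactly $i$ zero coordinates. Among the steps which change $\lfloor\alpha/N_j\rfloor$, each value of $|\lfloor\alpha/N_j\rfloor|$ occurs at most once. Since $\sum_{l\ge0}(1-\sigma^2)\sigma^{2l}=1$, the contribution of $j$ to the cost is at most
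\[
\sum_{i:\ j\text{ is $i$-active}}\lambda_i+\sigma^{2B-2}\max_i\lambda_i.
\]
The last term is harmless, since $|J|\sigma^{2B-2}\le|J|e^{-D^2}\lesssim1$.

If $j$ is $i$-active because of $\beta$, then $j_r=\lfloor\log_B\beta_r\rfloor$ for $d-i$ values of $r$. The vector $(\lfloor\log_B\beta_r\rfloor)_r$, with its entries truncated to $[-1,m+1]$, takes $O(m)$ values along the path. If $i\ge1$, then prescribing $d-i$ coordinates leaves $O(m^{i-1})$ elements of $J$. Hence there are $O(m^i)$ elements which are $i$-active. The $0$-active elements are pairwise comparable in $\bN^d$, so there is at most one. This proves \eqref{eq:cost}.

By construction, $W(\alpha)-W(\alpha+\ve_r)\ge\sum_jc_{j,r}(\alpha)$. Let $G$ be the sum of $[W]$ and of the appropriate rotations of the forms $Q_\sigma^{N_j}$. Rotations do not change diagonal forms, so $G$ controls $\sum_jU_jg^\sigma$. We have $G(1)=|J|Q(1)+W(0)\lesssim\Lambda$. Moreover, $G\ge0$. Indeed, $Q_\sigma\ge-[\sigma^{2|\alpha|}\omega(\alpha)]$, and so
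\[
G(\xi)\ge\liminf_{l\to\infty}G(z_1^l\xi)\ge0.
\]

All $U_jg$ have degree at most $B^{m+1}$. Let $T$ be the tuple obtained from $G$ by Proposition \ref{prop:model}. Let $\widetilde p$ be a de la Vall\'ee Poussin mean of the homogeneous expansion of $p$ which has degree at most $2B^{m+1}$ and agrees with $p$ up to degree $B^{m+1}$. Then $\|\widetilde p\|_\infty\le3$. Since
\[
\sum_j\|U_j(g-g^\sigma)\|_2\le|J|D^2(1-\sigma)\le1,
\]
we obtain $\Gamma\le3+G(1)\|\widetilde p(T)\|$.
\end{proof}

The points $\zeta_j$ will be chosen by means of the following identity.

\begin{lem}\label{lem:random}
Let $f$ and $b_{ij}$ be continuous functions on $\bT^d$ with $\int f=0$. Let $J_j\subset J\setminus\{j\}$ and $p=\sum_jU_jf\prod_{i\in J_j}V_ib_{ij}$. If the $\zeta_j$ are independent and uniformly distributed, then
\[
\mathbb E\Big\langle p,\sum_{l\in J}U_lg\Big\rangle=\langle f,g\rangle\sum_{j\in J}\prod_{i\in J_j}\int b_{ij}.
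\]
\end{lem}

\begin{proof}
Pair the $j$-th summand of $p$ with $U_lg$. If $l\ne j$, then $\zeta_j$ occurs only in $U_jf$, which has mean zero in $\zeta_j$. If $l=j$, then averaging over $\zeta_i$ replaces $V_ib_{ij}$ by $\int b_{ij}$, and $\langle U_jf,U_jg\rangle=\langle f,g\rangle$.
\end{proof}

\section{Preliminaries about permutations and lacunary series}\label{sec:prelim}

We need permutations with short common subsequences. Lexicographic constructions of the following kind are well known; see \cite{BBH}. Let $K\ge2$, let $\chi^1,\ldots,\chi^L\in\{\pm1\}^d$, and put $M=K^L$. A \emph{label} is an element $\nu\in\{1,\ldots,K\}^L$. Let $\pi_r(\nu)\in\{1,\ldots,M\}$ be the rank of $(\chi^1_r\nu_1,\ldots,\chi^L_r\nu_L)$ in the lexicographic order. Explicitly,
\begin{equation}\label{eq:pi}
\pi_r(\nu)=\frac{M+1}2+\sum_{l=1}^L\chi^l_rK^{L-l}\Big(\nu_l-\frac{K+1}2\Big).
\end{equation}

\begin{lem}\label{lem:chain}
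A set of labels on which $\pi_r$ and $\pi_s$ induce the same order has at most $K^{\#\{l:\chi^l_r=\chi^l_s\}}$ elements.
\end{lem}

\begin{proof}
The first position $l$ at which two of its elements differ satisfies $\chi^l_r=\chi^l_s$. So its elements are determined by their entries at these positions.
\end{proof}

Put $v_\nu=(4^{\pi_1(\nu)},\ldots,4^{\pi_d(\nu)})$ and $R=2\cdot4^M$. The next lemma is an iterated version of Fournier's construction \cite{Fournier}.

\begin{lem}\label{lem:Fournier}
There is a polynomial $\Phi$ with $\|\Phi\|_\infty\le1$ whose exponents lie in $[1,R]^d$ and which satisfies $\wh\Phi(v_\nu)=e^{-L/2}M^{-1/2}$ for all $\nu$.
\end{lem}

\begin{proof}
Given functions $f_1,\ldots,f_K$ on $\bT^d$ which are bounded by $1$, let $\mathcal F(f_1,\ldots,f_K)$ be the upper right entry of
\[
e^{-1/2}\prod_{c=1}^K\begin{bmatrix}1&K^{-1/2}f_c\\-K^{-1/2}\overline{f_c}&1\end{bmatrix}.
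\]
Each factor in the product has norm at most $(1+1/K)^{1/2}$, so this function is bounded by $1$. It is a linear combination of products $f_{c_1}\overline{f_{c_2}}f_{c_3}\cdots f_{c_{2i+1}}$ with $c_1<\ldots<c_{2i+1}$, and its linear part is $(eK)^{-1/2}\sum_cf_c$.

Set $\Phi_\nu=z^{v_\nu}$ for labels $\nu$. For shorter words $\nu'$, define recursively $\Phi_{\nu'}=\mathcal F(\Phi_{\nu'1},\ldots,\Phi_{\nu'K})$, and let $\Phi$ correspond to the empty word. Then $\Phi$ is a linear combination of monomials with exponents $\sum_\nu n_\nu v_\nu$, where the $n_\nu\in\{0,\pm1\}$ are not all zero.

For each $r$, the label which maximizes $\pi_r$ among those with $n_\nu\ne0$ has $n_\nu=1$. This follows by induction, since that label comes from the first or the last factor of one of the products above, and neither factor is conjugated. Thus the exponents lie in $[1,R]^d$. An exponent determines the numbers $n_\nu$, so only linear parts contribute to $\wh\Phi(v_\nu)$.
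\end{proof}

We will also use two elementary facts. If all frequencies of a trigonometric polynomial $h_1$ lie in $(-N,N)^d$, then for every continuous $h_2$,
\begin{equation}\label{eq:lac}
\int h_1(z)h_2(z^{[N]})=\int h_1\int h_2.
\end{equation}
If $w,c>0$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\frac{|x+y_1+\ldots+y_l|^2}{w+lc}\le\frac{|x|^2}{w}+\frac{|y_1|^2+\ldots+|y_l|^2}{c}.
\end{equation}
Finally, for a positive integer $H$, let $F_H$ be the product Fej\'er kernel on $\bT^d$. Thus $F_H=|q|^2$ for $q=H^{-d/2}\sum_{0\le\gamma\le(H-1)\one}z^\gamma$, and $\wh{F_H}(v)=\prod_r(1-|v_r|/H)_+$.

\section{Proof of Theorem \ref{thm:main} for \texorpdfstring{$d\ge4$}{d>3}}\label{sec:proof}

In this section, $Z$ is the set of multi-indices with at least three zero coordinates. We say that a form $Q$ has \emph{lower bound $\lambda$} if $Q(\xi)\ge-\lambda\|\Pi\xi\|_2^2$ for all $\xi$. This implies that $Q(1)\ge0$. We begin with a polynomial which is controlled cheaply, but is not concentrated on a small set.

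\begin{lem}\label{lem:start}
For every integer $H\ge2$, there is a polynomial $\Theta$ of degree at most $dH$ with $\Theta(0)=0$, $\|\Theta\|_2=1$ and $\|\Theta\|_\infty\lesssim\sqrt{\log H}$ which is controlled by a form $Q$ with lower bound $O(\sqrt{\log H})$ and with $Q(1)\lesssim H^{-1/2}\sqrt{\log H}$.
\end{lem}

\begin{proof}
Let $\alpha_*$ denote the third smallest coordinate of $\alpha$, so that $\alpha\in Z$ if and only if $\alpha_*=0$. Put $\varphi(\alpha,\beta)=\alpha_*/(\alpha_*+\beta_*)$, where $0/0=1/2$. With signs to be chosen later, let
\[
\Theta=H^{-d/2}\sum_{v\in\{1,\ldots,H\}^d}\pm z^v,\qquad
\kappa(z^\alpha,z^\beta)=\wh\Theta(\alpha+\beta)\varphi(\alpha,\beta).
\]
Then \eqref{eq:c1} holds for $\Theta$, and $\partial_r\kappa(z^\alpha,z^\beta)=\wh\Theta(\alpha+\beta+\ve_r)\psi_r(\alpha,\beta)$, where
\[
\psi_r(\alpha,\beta)=\varphi(\alpha+\ve_r,\beta)-\varphi(\alpha,\beta+\ve_r).
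\]
The function $\psi_r$ is symmetric, and $0\le\psi_r(\alpha,\beta)\le2/(1+\alpha_*+\beta_*)$.

Let $I=\{0,\ldots,H\}^d$. For $\alpha\in I$, put $c_r(\alpha)=H^{-3/2}$ if $\alpha+\ve_r\in Z$, and $c_r(\alpha)=H^{-1}$ otherwise. Put $c_r=0$ off $I$. If $\alpha+\ve_r\in Z$ and $\beta\notin Z$, then $\psi_r(\alpha,\beta)=0$. So whenever $\alpha,\beta\in I$ and $\psi_r(\alpha,\beta)\ne0$, either both $\alpha$ and $\beta$ lie in $Z$, or $c_r(\alpha)c_r(\beta)=H^{-2}$. There are $O((1+l)^2H^{d-3})$ elements $\beta\in I$ with $\beta_*=l$. Hence, for every $\alpha\in I$,
\begin{equation}\label{eq:rows}
\sum_{\beta\in I}\frac{H^{-d}\psi_r(\alpha,\beta)^2}{c_r(\alpha)c_r(\beta)}
\lesssim H^{3-d}|I\cap Z|+H^{2-d}\sum_{\beta\in I}\frac1{(1+\beta_*)^2}\lesssim1.
\end{equation}

We use the following form of the noncommutative Khintchine inequality \cite[Theorem 4.1.1]{Tropp}. For $l\times l$ matrices $X_v$ and independent random signs,
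\[
\mathbb E\Big\|\sum\pm X_v\Big\|\le\sqrt{2\log(2l)}\,\max\Big(\Big\|\sum X_vX_v^*\Big\|,\Big\|\sum X_v^*X_v\Big\|\Big)^{1/2}.
\]
The matrix $\big(\partial_r\kappa(z^\alpha,z^\beta)(c_r(\alpha)c_r(\beta))^{-1/2}\big)_{\alpha,\beta\in I}$ is such a sum, and each $X_v$ has at most one non-zero entry in every row and column. By \eqref{eq:rows}, its expected norm is $O(\sqrt{\log H})$. The same inequality applies to the diagonal matrix of the values of $\Theta$ on a grid of $O(H^d)$ points. By Bernstein's inequality, it follows that $\mathbb E\|\Theta\|_\infty\lesssim\sqrt{\log H}$. Thus there are signs and a number $A_0\lesssim\sqrt{\log H}$ such that $\|\Theta\|_\infty\le A_0$ and
\[
2|\partial_r\kappa(\xi,\eta)|\le A_0\big([c_r](\xi)+[c_r](\eta)\big)\qquad(1\le r\le d).
\]

Let $s(\alpha)=H^{-1}\sum_r\min(\alpha_r,H+1)\in[0,2d]$ and
\[
w(\alpha)=H^{-1/2}(2d-s(\alpha))-1_{\{\alpha\notin Z\}}\,s(\alpha).
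\]
Then $w(\alpha)-w(\alpha+\ve_r)\ge c_r(\alpha)$ for all $\alpha$ and $r$. So $Q=A_0[w]$ controls $\Theta$. It has lower bound $2dA_0$, and $Q(1)=2dA_0H^{-1/2}$.
\end{proof}

For the rest of this section, let $\chi^1,\ldots,\chi^L$ be the non-constant elements of $\{\pm1\}^d$, so that $L=2^d-2$. Any two coordinates agree in $L/2-1$ of these vectors. Hence the bound in Lemma \ref{lem:chain} is
\[
h=\sqrt M/K.
\]
The next lemma is the key step. It will allow us to multiply a controlled polynomial by a non-constant density at almost no cost.

\begin{lem}\label{lem:key}
Let $S=\sum_\nu\theta_\nu z^{v_\nu}$, where $0\le\theta_\nu\le M^{-1/2}$. Then there is a decreasing form $Q'$ with $Q'(1)=0$ and
\[
Q'(\xi)\ge\int|\Pi\xi|^2\re S-\frac{2d^2}K\|\Pi\xi\|_2^2\qquad(\xi\in\cP).
\]
\end{lem}

\begin{proof}
Let $Y$ be the set of $\beta\in\bZ^d$ with at least three non-negative coordinates. Let $(e_\beta)_{\beta\in Y}$ be the standard basis of $\ell^2(Y)$, and put $e_\beta=0$ for $\beta\notin Y$. Define $\varphi_\nu(\alpha)=1$ if $\alpha_r\ge v_{\nu,r}/2$ for all but at most one $r$, and $\varphi_\nu(\alpha)=0$ otherwise. This function is increasing on $\bZ^d$ and vanishes on $Z$. Put
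\[
c_\nu=\frac{K\theta_\nu}{2d^2},\qquad c=\frac1{2d^2h},
\]
so that $0\le c_\nu\le c$. Define a linear map $X:\cP\to\ell^2(Y)$ by
\[
Xz^\alpha=e_{-\alpha}-\sum_\nu c_\nu\varphi_\nu(\alpha)e_{v_\nu-\alpha}.
\]

A \emph{crossing} is a triple $(\nu,\alpha,r)$ with $\alpha\in\bN^d$ such that
\[
\varphi_\nu(\alpha)=0,\qquad\varphi_\nu(\alpha+\ve_r)=1,\qquad\beta:=v_\nu-\alpha-\ve_r\in Y.
\]
We call $\alpha\to\alpha+\ve_r$ its \emph{input step} and $\beta\to\beta+\ve_r$ its \emph{output step}. If $\beta\in Y$, then $\beta+\ve_r\in Y$, and
\begin{equation}\label{eq:X}
(Xz_r\xi)_\beta=(X\xi)_{\beta+\ve_r}-\sum c_\nu\wh\xi(\alpha),
\end{equation}
where the sum is over the crossings with output step $\beta\to\beta+\ve_r$.

We claim that a path contains the input steps of at most $d^2h$ crossings, and the output steps of at most $d^2h$ crossings. Let $I_{\nu,r}=[v_{\nu,r}/2,v_{\nu,r}]$. For fixed $r$, these intervals are disjoint and are ordered by $\pi_r$. In a crossing, $\alpha_r+1=v_{\nu,r}/2$, and there is exactly one $s\ne r$ with $\alpha_s<v_{\nu,s}/2$. Hence
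\[
\beta_r\in I_{\nu,r}\quad\text{and}\quad\beta_s\in I_{\nu,s}.
\]
Since $\beta\in Y$, there is $t\notin\{r,s\}$ with $\beta_t\ge0$. Hence
\[
\alpha_r+1\in I_{\nu,r}\quad\text{and}\quad\alpha_t\in I_{\nu,t}.
\]
Now fix a path and two coordinates $r\ne s$. The labels $\nu$ for which the $(r,s)$-projection of the path meets $I_{\nu,r}\times I_{\nu,s}$ are ordered in the same way by $\pi_r$ and $\pi_s$. By Lemma \ref{lem:chain}, there are at most $h$ of them. Since $\varphi_\nu$ is monotone, each label contributes at most one input step and at most one output step to the path. This proves the claim.

Let $k_{\rm in}(\alpha)$ be the largest number of crossings whose input steps lie on one path ending at $\alpha$. Define $k_{\rm out}$ in the same way using output steps. Put $w=1-ck_{\rm in}$ and $W=1-ck_{\rm out}$. By the claim, both functions take values in $[1/2,1]$. Along any step, $w$ drops by at least $c$ times the number of crossings with this input step. The same holds for $W$ and output steps. Consider the positive form
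\[
G(\xi)=[w](\xi)+\sum_{\beta\in Y}\frac{|(X\xi)_\beta|^2}{W(\beta)}.
\]
By \eqref{eq:X} and \eqref{eq:CS},
\[
\frac{|(Xz_r\xi)_\beta|^2}{W(\beta)}\le\frac{|(X\xi)_{\beta+\ve_r}|^2}{W(\beta+\ve_r)}+c\sum|\wh\xi(\alpha)|^2,
\]
where the sum is as in \eqref{eq:X}. After summation over $\beta$, the last terms add up to at most $\Delta_r[w](\xi)$. Thus $G$ is decreasing.

Let $\alpha\in Z$. Then $w(\alpha)=1$, because all $\varphi_\nu$ vanish at $\alpha$ and hence below $\alpha$. Also $W(-\alpha)=1$, because an output step starts at a point with a positive coordinate. Moreover, $Xz^\alpha=e_{-\alpha}\ne0$ and $\varphi_\nu(\alpha+v_\nu)=1$. Therefore, in the basis of monomials, the row of $G$ with index $\alpha$ has the entry $2$ at $\alpha$, the entry $-c_\nu$ at $\alpha+v_\nu$, and zeros elsewhere. The same row of the form $\int|\xi|^2\re S$ has the entry $\theta_\nu/2$ at $\alpha+v_\nu$ and zeros elsewhere, since $\alpha-v_\nu\notin\bN^d$. Consequently, all rows of
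\[
Q'(\xi)=\int|\xi|^2\re S+\frac{d^2}K\big(G(\xi)-2\|\xi\|_2^2\big)
\]
with index in $Z$ vanish. In other words, $Q'(\xi)=Q'(\Pi\xi)$. This gives $Q'(1)=0$ and, since $G\ge0$, the asserted inequality. Finally, $\Delta_rQ'=(d^2/K)\Delta_rG\ge0$.
\end{proof}

We now fix the parameters. Let $m$ be large in terms of $d$, and put
\begin{gather*}
\delta=(4d\log m)^{-1/2},\qquad\tau=m^{-2d},\qquad\gamma=2^{-d-1}e^{-L/2},\\
K=\lceil128d^2\gamma^{-2}(\log m)^2\rceil,\qquad N=3R.
\end{gather*}
Here $M=K^L$ and $R=2\cdot4^M$, as in Section \ref{sec:prelim}. Let
\[
y=M^{-1/2}\re\sum_\nu z^{v_\nu},\qquad\rho_0=\max(1+\delta y,0),\qquad\rho=F_R*\rho_0.
\]
Then $\rho$ is a non-negative trigonometric polynomial with frequencies in $(-R,R)^d$. We have
\begin{equation}\label{eq:rho}
\rho=1+\re S+E,\qquad S=\sum_\nu\theta_\nu z^{v_\nu},\qquad2^{-d}\delta\le\sqrt M\,\theta_\nu\le1,
\end{equation}
where $E=F_R*(-1-\delta y)_+\ge0$.

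The error $E$ is small. As a function of $z_r$, the function $y$ is a lacunary cosine sum with ratio $4$. So the inequality $e^{a\cos\vartheta}\le\cosh a+\sinh a\cos\vartheta$ gives
\[
\int e^{-y/\delta}\,dz_r\le\cosh\big(\delta^{-1}M^{-1/2}\big)^M\le e^{1/(2\delta^2)}.
\]
Since $(-1-\delta y)_+\le e^{-1/\delta^2-y/\delta}$, we conclude that
\begin{equation}\label{eq:E}
\int E\,dz_r\le\tau
\end{equation}
for every $r$ and all values of the other variables.

\begin{lem}\label{lem:step}
Suppose that $Q$ controls $g$ and has lower bound $\lambda\ge0$. Then $\rho\,u^{N-R}g(z^{[N]})$ is controlled by a form $Q_+$ which has lower bound $(1+2d^2/K)\lambda$ and satisfies
\[
Q_+(1)\le(1+\tau)Q(1)+(2d+2)\tau\lambda.
\]
\end{lem}

\begin{proof}
Write $F_R=|q|^2$ as in Section \ref{sec:prelim}. The rotations $q_\zeta(z)=q(\overline\zeta z)$ are symmetric of order $R-1$, and $\int|q_\zeta|^2\rho_0(\zeta)\,d\zeta=\rho$. We integrate the conclusions of Lemma \ref{lem:scale}(b) over $\zeta$. This shows that
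\[
Q_1(\xi)=\int Q^N(q_\zeta\xi)\rho_0(\zeta)\,d\zeta
\]
controls $\rho\,u^{N-R}g(z^{[N]})$, that $Q_1(1)\le(1+\tau)Q(1)$, and that
\[
Q_1(\xi)\ge-\lambda\int|\Pi\xi|^2\rho.
\]

The polynomial $\xi-\Pi\xi$ is an orthogonal sum of $d$ polynomials, the $r$-th of which does not depend on $z_r$. By \eqref{eq:E}, we get $\int|\xi-\Pi\xi|^2E\le d\tau\|\xi\|_2^2$. Let $Q'$ be the form from Lemma \ref{lem:key}, and put
\[
Q_2(\xi)=Q'(\xi)+2\int|\xi|^2E+2d\tau\|\xi\|_2^2.
\]
This form is decreasing, and $Q_2(1)\le(2d+2)\tau$. By \eqref{eq:rho},
\[
\int|\Pi\xi|^2\rho\le(1+2d^2/K)\|\Pi\xi\|_2^2+Q_2(\xi).
\]
Thus we may take $Q_+=Q_1+\lambda Q_2$.
\end{proof}

Iterating this lemma produces the Riesz product
\[
\mu=\prod_{l=0}^{K-1}\rho(z^{[N^l]}).
\]
We next show that a bounded analytic function separates $\mu$ from the origin.

\begin{lem}\label{lem:peak}
There is a function $b$ in the polydisc algebra such that $|b|^2+|1-b|^2\le1$, $b(0)=(1+m^{-d})^{-1}$, and
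\[
\int|b(z)|\,\mu(z)\,|\Theta(z^{[N^K]})|^2\le m^{-d}\|\Theta\|_2^2
\]
for every polynomial $\Theta$.
\end{lem}

\begin{proof}
Let $\Phi$ be as in Lemma \ref{lem:Fournier}, and put $x=(\gamma\delta/4)\re\Phi$. By \eqref{eq:rho} and \eqref{eq:E}, we have $\int\rho\re\Phi\ge\gamma\delta-\tau$ and $\int\rho\le1+\tau$. Hence, for large $m$,
\begin{equation}\label{eq:gain}
\int\rho\,(1-x+2x^2)\le1-\frac{\gamma^2\delta^2}{8}+3\tau\le1-\frac{\gamma^2\delta^2}{16}.
\end{equation}
Let $P_l=\prod_{i<l}(1+x(z^{[N^i]}))$ and
\[
F=1+\frac{\gamma\delta}4\sum_{l=0}^{K-1}\Phi(z^{[N^l]})P_l.
\]
In each variable, the exponents of $\Phi(z^{[N^l]})$ are at least $N^l$, and the frequencies of $P_l$ have modulus less than $N^l$. Thus $F\in\cP$ and $F(0)=1$. On $\bT^d$, we have $\re F=P_K>0$.

Put $b=(1+m^{-d}F)^{-1}$. Since $\re F>0$ on $\overline{\bD}^d$, the first two assertions hold. Moreover, $|b|\le m^d/P_K$ on $\bT^d$, and $(1+x)^{-1}\le1-x+2x^2$ because $|x|\le1/2$. The integrand in \eqref{eq:gain} has frequencies in $(-N,N)^d$. By \eqref{eq:lac} and the choice of $K$, the integral in the statement is therefore at most
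\[
m^d(1-\gamma^2\delta^2/16)^K\|\Theta\|_2^2\le m^{-d}\|\Theta\|_2^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\,(a)]
Let $\Theta$ be given by Lemma \ref{lem:start} with $H=m^{4d}$, and apply Lemma \ref{lem:step} $K$ times. With $a=(N-R)(1+N+\ldots+N^{K-1})$, the polynomial
\[
g=u^a\mu\,\Theta(z^{[N^K]})
\]
is then controlled by a form $Q$ with lower bound $O(\sqrt{\log m})$ and with
\[
Q(1)\lesssim K\tau\sqrt{\log m}\lesssim m^{-d}.
\]
We have $\deg g\le d(H+1)N^K$ and $\|g\|_2\le(1+\sqrt M)^K$. Hence Proposition \ref{prop:sum} applies, with $\lambda_i=0$ for $i\ge3$, and with
\[
\log D\lesssim KM\lesssim(\log m)^{2L+2},\qquad\Lambda\lesssim m^2\sqrt{\log m}.
\]

It remains to find $p$. Let $b$ be as in Lemma \ref{lem:peak}, and put
\[
f=\|\Theta\|_\infty^{-1}\,u^a\,\Theta(z^{[N^K]})\,(1-b)^2.
\]
Then $f(0)=0$ and $|f|\le1-|b|^2$. We have $|1-(1-b)^2|\le2|b|$, and $\int\mu\,|\Theta(z^{[N^K]})|^2\ge1$ by \eqref{eq:lac}. So Lemma \ref{lem:peak} gives
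\[
|\langle f,g\rangle|\ge\frac{1-2m^{-d}}{\|\Theta\|_\infty}\gtrsim\frac1{\sqrt{\log m}}.
\]
Order $J$ linearly in any way, and let
\[
p=\sum_{j\in J}U_jf\prod_{i<j}V_i(b^2).
\]
This function belongs to the polydisc algebra. Since $|U_jf|\le1-|V_j(b^2)|$ on $\bT^d$, a telescoping sum shows that $\|p\|_\infty\le1$. Moreover, $\int b^2=b(0)^2$ and $b(0)^{2|J|}\gtrsim1$. By Lemma \ref{lem:random}, the points $\zeta_j$ can be chosen such that
\[
\Gamma\gtrsim m^{d-1}/\sqrt{\log m}.
\]

Proposition \ref{prop:sum} now yields $\widetilde p$ and $T$ with
\[
\|\widetilde p(T)\|\gtrsim\frac{m^{d-3}}{\log m}\,\|\widetilde p\|_\infty,\qquad\log n_0\lesssim m(\log m)^{2L+2}.
\]
Given a large $n$, we can choose $m\asymp\log n/(\log\log n)^{2L+2}$ such that $n_0\le n$. We then pad the matrices with zeros. Since $(d-3)(2L+2)+1\le d\,2^{d+1}$, this proves the assertion for large $n$. For the finitely many remaining $n$, take $p=1$.
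\end{proof}

\section{Three commuting contractions}\label{sec:three}

Let $d=3$. Here $|J|\asymp m^2$, so we need a form whose lower bound vanishes on a larger set. In this section, $Z$ is the set of multi-indices with at least two zero coordinates, and $\Pi$ is the corresponding projection. We use the sign vectors $(-1,1,1)$, $(1,-1,1)$ and $(1,1,-1)$, for which the bound in Lemma \ref{lem:chain} is $K$. Let
\[
m=K^3,\qquad q=m^{-1/2}\sum_\nu z^{\pi(\nu)},\qquad q'=m^{-1/2}\sum_{l=0}^{m-1}u^l,
\]
where $\pi=(\pi_1,\pi_2,\pi_3)$. By \eqref{eq:pi}, the polynomial $q$ is symmetric of order $m+1$. The polynomial $q'$ is symmetric of order $m-1$. The following is the counterpart of Lemma \ref{lem:key}.

\begin{lem}\label{lem:key3}
There is a decreasing form $Q'$ with $Q'(1)=0$ and
\[
Q'(\xi)\ge\|q\Pi\xi\|_2^2-6K\|\Pi\xi\|_2^2\qquad(\xi\in\cP).
\]
\end{lem}

\begin{proof}
Say that a label $\nu$ \emph{crosses} the step $\beta\to\beta+\ve_r$ if $\alpha=\beta-\pi(\nu)$ satisfies $\alpha\in Z$ and $\alpha+\ve_r\notin Z$. In this case, $\beta$ agrees with $\pi(\nu)$ in two coordinates. A label crosses at most one step of a given path. By Lemma \ref{lem:chain}, a path therefore has at most $3K$ crossings. Let $k(\beta)$ be the largest number of crossings on a path ending at $\beta$, and put
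\[
W=\frac12+\frac{k}{6K}\in[1/2,1],\qquad Q'(\xi)=[1/W](q\Pi\xi)-6K\|\Pi\xi\|_2^2.
\]
We only have to check that $Q'$ is decreasing.

Fix $r$. Let $\xi'$ be the part of $\xi$ supported on those $\alpha\in Z$ with $\alpha+\ve_r\notin Z$. Then $\Pi z_r\xi=z_r(\Pi\xi+\xi')$, and $\|\Pi z_r\xi\|_2^2=\|\Pi\xi\|_2^2+\|\xi'\|_2^2$. The coefficient of $q\Pi z_r\xi$ at $\beta+\ve_r$ is
\[
\wh{q\Pi\xi}(\beta)+m^{-1/2}\sum_\nu\wh{\xi'}(\beta-\pi(\nu)).
\]
Only labels which cross $\beta\to\beta+\ve_r$ contribute to this sum, and $W$ increases along this step by at least $1/(6K)$ for each of them. Applying \eqref{eq:CS} and summing over $\beta$, we obtain
\[
[1/W](q\Pi z_r\xi)\le[1/W](q\Pi\xi)+6K\|\xi'\|_2^2.
\]
Hence $Q'(z_r\xi)\le Q'(\xi)$.
\end{proof}

\begin{lem}\label{lem:g3}
Let $N=4m$ and $\mu=|q'(z)|^2|q(z^{[N]})|^2$. There is an integer $a$ with $m^7\le a\lesssim m^7$ such that $g=u^a\mu$ satisfies the hypotheses of Proposition \ref{prop:sum} with $\log D\lesssim\log m$ and $\Lambda\lesssim m^{4/3}$.
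\end{lem}

\begin{proof}
Let $\kappa(z^\alpha,z^\beta)=1$ if $\alpha+\beta=\one$ and $|\alpha|\ge2$, and let $\kappa(z^\alpha,z^\beta)=0$ otherwise. If $\{r,s,t\}=\{1,2,3\}$, then
\[
\partial_r\kappa(\xi,\eta)=\wh\xi(\ve_s)\wh\eta(\ve_t)+\wh\xi(\ve_t)\wh\eta(\ve_s).
\]
The form $Q_0(\xi)=-\|\Pi\xi\|_2^2$ satisfies $\Delta_rQ_0(\xi)\ge|\wh\xi(\ve_s)|^2+|\wh\xi(\ve_t)|^2$. Thus $Q_0$ controls $u$.

We apply Lemma \ref{lem:scale}(b) three times. First, we use the constant polynomial $1$ and the scale $m^5$. Second, we use $q$ and the scale $N$, and add the form of Lemma \ref{lem:key3}. The resulting form is at least $-6K\|\Pi\xi\|_2^2$. Third, we use $q'$ and the scale $N$. We obtain a form $Q$ which controls $u^a\mu$, where
\[
a=N-m+N(N-m-2)+N^2(2m^5-1).
\]
It satisfies $Q(1)=0$ and $Q(\xi)\ge-6K\|q'\Pi\xi\|_2^2$.

Write $\Pi\xi=\xi^{(0)}+\xi^{(1)}+\xi^{(2)}+\xi^{(3)}$, where the exponents of $\xi^{(0)}$ have no zero coordinate, and $\xi^{(r)}$ does not depend on $z_r$ for $r\ge1$. Since $|q'|^2\le m$ and $\int|q'|^2dz_r=1$, we have
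\[
\|q'\Pi\xi\|_2^2\le4m\|\xi^{(0)}\|_2^2+4\sum_{r=1}^3\|\xi^{(r)}\|_2^2.
\]
So we may take $\lambda_0=24Km$, $\lambda_1=24K$ and $\lambda_2=\lambda_3=0$. Then $\Lambda=48Km=48m^{4/3}$. Finally, $\deg g\lesssim m^7$ and $\|g\|_2\le m^2$.
\end{proof}

To construct $p$, we replace the peak function of Lemma \ref{lem:peak} by outer functions in a single variable. This is possible because, of any two elements of $\bN^3$, one exceeds the other in at most one coordinate.

\begin{proof}[Proof of Theorem \ref{thm:main}\,(b)]
Let $g=u^a\mu$ be as in Lemma \ref{lem:g3}. We have $0\le\mu\le m^2$, and $\int\mu=1$ by \eqref{eq:lac}. By \eqref{eq:pi}, the polynomial $q^2$ has at most $(2K)^3=8m$ non-zero coefficients, and their sum is $m$. Hence $\int|q|^4\ge m/8$. Similarly, $\int|q'|^4\ge m/2$. Another application of \eqref{eq:lac} gives $\int\mu^2\ge m^2/16$.

The frequencies of $\mu$ lie in $(-N^2,N^2)^3$. Let $H=2N^2$ and
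\[
\psi=m^{-2}F_H*\mu,\qquad f=u^a\psi.
\]
Then $0\le\psi\le1$ and $\int f=0$. Since $\wh{F_H}\ge1/8$ at all frequencies of $\mu$,
\[
\langle f,g\rangle=\int\psi\mu\ge2^{-7}.
\]

For each $r$, let $h_r$ be the trigonometric polynomial without negative powers of $z_r$ such that $\re h_r=m^{-2}\mu$ and $\int h_r\,dz_r=m^{-2}\int\mu\,dz_r$. Put $b_r=F_H*e^{-h_r}$. This trigonometric polynomial has frequencies in $(-H,H)^3$ and contains no negative powers of $z_r$. Since $1-x\le e^{-x}\le1-x/2$ on $[0,1]$, we have
\begin{equation}\label{eq:br}
|b_r|\le1-\psi/2\le e^{-\psi/2},\qquad
\int b_r=\int\exp\Big(-m^{-2}\int\mu\,dz_r\Big)\ge1-m^{-2}.
\end{equation}

For distinct $i,j\in J$, write $i\to j$ if $i_s\le j_s$ for two values of $s$. In this case, let $r(i,j)$ be the remaining index. At least one of $i\to j$ and $j\to i$ holds. Define
\[
p=\frac15\sum_{j\in J}U_jf\prod_{i\to j}V_ib_{r(i,j)}.
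\]
This is an analytic polynomial. Indeed, the exponents of $z_s$ in $U_jf$ are at least $(a-H)B^{j_s}$. If $i\to j$, then the exponents of $z_s$ in $V_ib_{r(i,j)}$ are at least $-HB^{j_s}$. Finally, $a\ge(|J|+1)H$, because $|J|\le m^2$, $H=32m^2$ and $m\ge8$.

We claim that $\|p\|_\infty\le1$. Fix $z\in\bT^3$, and put $t_j=V_j\psi(z)\in[0,1]$ and $s_j=\sum_{i\to j}t_i$. For $y\ge0$, let $\Sigma(y)=\sum_{s_j\le y}t_j$. Expanding the square and using that every pair is joined by an arrow, we find that $\Sigma(y)^2\le2y\Sigma(y)+\Sigma(y)$. Thus $\Sigma(y)\le2y+1$. By \eqref{eq:br},
\[
5|p(z)|\le\sum_jt_je^{-s_j/2}=\frac12\int_0^\infty\Sigma(y)e^{-y/2}\,dy\le5,
\]
as claimed.

By Lemma \ref{lem:random} and \eqref{eq:br}, the points $\zeta_j$ can be chosen such that
\[
\Gamma\gtrsim|J|(1-m^{-2})^{|J|}\gtrsim m^2.
\]
For large $m$, Proposition \ref{prop:sum} and Lemma \ref{lem:g3} therefore yield $\widetilde p$ and $T$ with
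\[
\|\widetilde p(T)\|\gtrsim m^{2/3}\|\widetilde p\|_\infty,\qquad\log n_0\lesssim m\log m.
\]
Given a large $n$, choose a cube $m\asymp\log n/\log\log n$ such that $n_0\le n$, and conclude as in part (a).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ando} T.~And\^o, \emph{On a pair of commutative contractions}, Acta Sci. Math. (Szeged) \textbf{24} (1963), 88--90.

\bibitem{BBH} P.~Beame, E.~Blais, and D.-T.~Huynh-Ngoc, \emph{Longest common subsequences in sets of permutations}, arXiv:0904.1615.

\bibitem{CD} M.~J.~Crabb and A.~M.~Davie, \emph{von Neumann's inequality for Hilbert space operators}, Bull. London Math. Soc. \textbf{7} (1975), 49--50.

\bibitem{Dixon} P.~G.~Dixon, \emph{The von Neumann inequality for polynomials of degree greater than two}, J. London Math. Soc. (2) \textbf{14} (1976), 369--375.

\bibitem{Fournier} J.~J.~F.~Fournier, \emph{An interpolation problem for coefficients of $H^\infty$ functions}, Proc. Amer. Math. Soc. \textbf{42} (1974), 402--408.

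\bibitem{GKT} R.~Gupta, S.~Kumar, and S.~Trivedi, \emph{Von Neumann's inequality for commuting operator-valued multishifts}, arXiv:1805.03547.

\bibitem{H17} M.~Hartz, \emph{Von Neumann's inequality for commuting weighted shifts}, Indiana Univ. Math. J. \textbf{66} (2017), 1065--1079.

\bibitem{H25} M.~Hartz, \emph{On von Neumann's inequality on the polydisc}, Math. Ann. \textbf{391} (2025), 5235--5264.

\bibitem{HW} M.~Hartz and Y.~Wang, \emph{On the Schur--Agler norm}, arXiv:2602.14047.

\bibitem{vN} J.~von Neumann, \emph{Eine Spektraltheorie f\"ur allgemeine Operatoren eines unit\"aren Raumes}, Math. Nachr. \textbf{4} (1951), 258--281.

\bibitem{Paulsen} V.~Paulsen, \emph{Completely bounded maps and operator algebras}, Cambridge University Press, 2002.

\bibitem{Pisier} G.~Pisier, \emph{Similarity problems and completely bounded maps}, second ed., Lecture Notes in Mathematics, vol.~1618, Springer, 2001.

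\bibitem{Tropp} J.~A.~Tropp, \emph{An introduction to matrix concentration inequalities}, Found. Trends Mach. Learn. \textbf{8} (2015), 1--230.

\bibitem{Var} N.~Th.~Varopoulos, \emph{On an inequality of von Neumann and an application of the metric theory of tensor products to operators theory}, J. Funct. Anal. \textbf{16} (1974), 83--100.

\bibitem{Triples} \emph{Von Neumann inequality cannot hold up to a universal constant for commuting triples}, preprint (2026), arXiv:2612.33651.

\end{thebibliography}

\end{document}
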